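\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bd}{\partial}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Arn}{\mathrm{Arn}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\cl}{\mathrm{cl}_{\bS}}
\newcommand{\Ham}{\mathrm{Ham}}

\title[A converse to the cup-length estimate]{A converse to the cup-length estimate for Lagrangian intersections in cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

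\begin{document}

\begin{abstract}
We determine, up to a universal factor, the least number of points in which the zero-section of a cotangent bundle can meet a Hamiltonian image of itself. If the closed connected manifold $L$ has cup-length $q$ in twisted generalized cohomology, this number lies between $q+1$ and $8q+17$. The lower bound is due to Moyaux and Vandembroucq. We prove the upper bound, with no hypothesis on the dimension or the fundamental group. The argument also shows that Arnol'd's conjecture in cotangent bundles holds up to a factor $4\log_{2}(\dim L+1)$. The proof turns the vanishing of cup products into functions with few critical points in a stable range, and uses a symplectic shear to move the handles of low index into that range.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $L$ be a closed connected manifold of dimension $n\ge 1$, identified with the zero-section of $T^{*}L$, and let $\Ham_{c}(T^{*}L)$ be the group of time-one maps of compactly supported Hamiltonian isotopies. This paper is about the number:
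\begin{equation*}
  \Arn(L)=\min\{\#(\phi(L)\cap L):\phi\in\Ham_{c}(T^{*}L)\},
\end{equation*}
where the intersections are allowed to be degenerate. Write $\Crit(L)$ for the least number of critical points of a smooth function on $L$. Graphs of exact one-forms show that $\Arn(L)\le\Crit(L)$. One of the conjectures originating in \cite{arnold} predicts that no Hamiltonian image does better than a graph:

\begin{conjecture}[Arnol'd]\label{conj:arnold}
  $\Arn(L)=\Crit(L)$.
\end{conjecture}

The basic result towards this is Hofer's theorem \cite{hofer85} that $\Arn(L)$ exceeds the cup-length of $L$. Laudenbach and Sikorav \cite{ls} gave a finite-dimensional proof. The estimate was extended to weakly-exact Lagrangians by Floer \cite{floer} and Hofer \cite{hofer88}. Alizadeh, Atallah and Cant \cite{aac} extended it to rational Lagrangians in semipositive convex-at-infinity manifolds, for Hamiltonian diffeomorphisms of small spectral norm. Their paper, which begins with Conjecture \ref{conj:arnold}, is the starting point of this one.

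A second line of work strengthens the invariant by means of stable homotopy theory; see Rudyak \cite{rudyak}, Hirschi and Porcelli \cite{hp}, Blakey \cite{blakey}, and Blakey and Bonciocat \cite{bb}. For cotangent bundles, Moyaux and Vandembroucq \cite{mv} proved that $\Arn(L)$ exceeds the $Q$-category of Scheerer, Stanley and Tanr\'e \cite{sst}.

On closed symplectic manifolds the analogous conjectures have recently been disproved, for fixed points in \cite{openai,jiao,bk} and for Lagrangian intersections in \cite{gong}. These examples all contain spheres or disks of non-zero symplectic area, so they say nothing about $T^{*}L$. For a general $L$ we know of no upper bound for $\Arn(L)$ in the literature other than $\Crit(L)$. This leaves open how much of the intersection problem the cup-length method is able to see. Our main theorem says that, up to a bounded factor, it sees all of it.

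\subsection{Main results}
A \emph{parametrized spectrum} $E$ over $L$ is a local system of spectra. It defines a twisted generalized cohomology group $H^{0}(L;E)$, consisting of homotopy classes of sections; other degrees are obtained by suspending $E$. Call a class \emph{reduced} if its restriction to a point is zero, and define the \emph{stable cup-length}:
\begin{equation*}
  \cl(L)=\max\{k:a_{1}\cup\dots\cup a_{k}\ne0\text{ for some reduced }a_{j}\in H^{0}(L;E_{j})\}.
\end{equation*}
The $E_{j}$ are arbitrary, and the product has coefficients in their fiberwise smash product. This homotopy invariant is at least the cup-length in any multiplicative cohomology theory. In particular $\cl(L)\ge1$, because of the top class with $\F_{2}$ coefficients. It is a reformulation of the $Q$-category; see \S\ref{sec:universal}.

\begin{theorem}\label{thm:main}
  Every closed connected manifold $L$ of positive dimension satisfies:
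  \begin{equation*}
    \cl(L)+1\le\Arn(L)\le 8\,\cl(L)+17.
  \end{equation*}
\end{theorem}

The first inequality is the theorem of \cite{mv}, and the second is the contribution of this paper. Its constants do not depend on the dimension. Hence any lower bound for $\#(\phi(L)\cap L)$ which is valid for all $\phi$, whether it comes from holomorphic curves, sheaves or generating functions, is at most linear in $\cl(L)$.

The twisting cannot be omitted. Let $K$ be a finite acyclic complex with $\pi_{1}(K)\ne1$, and let $L$ be the boundary of a regular neighborhood of the product $K^{j}$ in a Euclidean space of large dimension. Then $L$ is a homology sphere, so its ordinary cup-length is one. However, $L$ dominates $K^{j}$, and $K$ has a non-zero class of degree one with coefficients in a local system of vector spaces. The K\"unneth formula gives $\Arn(L)>\cl(L)\ge j$.

The upper bound persists in the setting of small energy considered in \cite{aac}:

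\begin{cor}\label{cor:small}
  Let $L$ be a closed connected Lagrangian in any symplectic manifold. There are compactly supported Hamiltonian diffeomorphisms $\phi$ of arbitrarily small Hofer norm with $\#(\phi(L)\cap L)\le 8\,\cl(L)+17$.
\end{cor}
\begin{proof}
  Let $H_{t}(q,p)$ generate a diffeomorphism of $T^{*}L$ realizing $\Arn(L)$. The flow of $\epsilon H_{t}(q,p/\epsilon)$ is conjugate to that of $H_{t}$ by a fiberwise dilation, so it gives the same number of intersection points. For small $\epsilon$ it is supported in a Weinstein neighborhood of $L$, and its Hofer length is $O(\epsilon)$.
\end{proof}

Theorem \ref{thm:main} also allows one to compare the intersection problems on different manifolds.

\begin{cor}\label{cor:compare}
  Let $L$ and $L'$ be closed connected manifolds of positive dimension.
  \begin{enumerate}
  \item If $L'$ is a homotopy retract of $L$, or a finite cover of $L$ of any degree, then $\Arn(L')\le 8\,\Arn(L)+9$.
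  \item $\Arn(L\times L')\le 8\,(\Arn(L)+\Arn(L'))+1$.
  \end{enumerate}
\end{cor}

In particular, $\Arn(L)$ is a homotopy invariant up to a bounded factor. Finally, running the construction with functions alone gives a lower bound in the terms of Conjecture \ref{conj:arnold}.

\begin{theorem}\label{thm:log}
  If $m=\Arn(L)$, then $\Crit(L)\le 4m\left(1+\log_{2}\frac{n+1}{m}\right)$. Consequently:
  \begin{equation*}
    \#(\phi(L)\cap L)\ge\frac{\Crit(L)}{4\log_{2}(n+1)}\quad\text{for all }\phi\in\Ham_{c}(T^{*}L).
  \end{equation*}
\end{theorem}

We do not determine the exact value of $\Arn(L)$, nor do we decide the equality in Conjecture \ref{conj:arnold}. The constants are not claimed to be optimal.

\subsection{Proof overview}
Suppose that all products of $m$ reduced classes vanish. We must produce an embedded Lagrangian, Hamiltonian isotopic to $L$, which meets $L$ in at most $8m+9$ points.

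\subsubsection{Functions in the stable range}
A single degenerate critical point can change a sublevel set by attaching the cone on a complicated complex. This principle goes back to Takens \cite{takens}; see also Cornea \cite{cornea}. Our hypothesis only concerns stable homotopy theory, so it is useful when the attaching maps lie in the range of the Freudenthal theorem.

Suppose a function has been constructed up to a sublevel set whose inclusion into $L$ is $r$-connected. We show that $2m$ more critical points suffice to make the inclusion $2r$-connected, as long as $2r$ stays below the middle dimension. The hypothesis exhibits what remains to be attached as a retract of something built from $m$ cones. A finite Eilenberg swindle removes the retract at the price of another $m$ cones.

Starting from a minimum and a maximum, one reaches the middle dimension after about $\log_{2}n$ doublings on each side. This proves Theorem \ref{thm:log}.

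\subsubsection{Shearing a minimum into a saddle}
All but the last doubling are spent on the handles of index below $n/4$. These handles can be collected in a product $V\times\R^{s}$, with $s$ approximately $n/4$, on which the function has the form $f_{0}(x)+|y|^{2}$. If $\eta$ is the momentum conjugate to $y$, the linear symplectomorphism:
\begin{equation*}
  (y,\eta)\mapsto(y+\eta,\eta)
\end{equation*}
fixes the zero-section and takes the graph of $\d(f_{0}-|y|^{2})$ to the graph of $\d(f_{0}+|y|^{2})$. For the purposes of Lagrangian intersections we may therefore work with $f_{0}-|y|^{2}$. Its Morse indices lie roughly between $n/4$ and $n/2$, so one doubling takes care of almost all of them. Shearing the simplified graph back gives a Lagrangian which need not be a graph, but which is still embedded. Doing the same near the maximum leaves four doublings in total, and this explains the factor $8$.

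The shear reflects the fact that the normal form of a clean intersection does not remember a Morse--Bott index; see Po\'zniak \cite{pozniak}, and \cite{bk} for a recent use of that normal form. The comparison between Lagrangian intersections and stable critical point theory is developed by Eliashberg and Gromov in \cite{eg}.

\section{From cup products to Lagrangian submanifolds}

\subsection{Parametrized spectra}

\subsubsection{Conventions}
A spectrum is \emph{$r$-connected} if its homotopy groups vanish in degrees at most $r$. A map of spaces is $r$-connected if its homotopy fibers are $(r-1)$-connected, and a pair is $r$-connected if the inclusion is.

We work in the stable $\infty$-category of functors from $L$ to spectra, with fiberwise smash product $\otimes$ and unit $\bS_{L}$; see \cite{abg}. Let $i$ be the inclusion of a base point of $L$. The fiber functor $i^{*}$ has a left adjoint $i_{!}$, and:
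\begin{equation}\label{eq:projection}
  i^{*}i_{!}Z\simeq\Sigma^{\infty}_{+}\Omega L\otimes Z,\qquad i_{!}Z\otimes E\simeq i_{!}(Z\otimes i^{*}E).
\end{equation}
Objects of the form $i_{!}Z$ will be called \emph{induced}. The homotopy groups and the connectivity of $E$ are by definition those of $i^{*}E$. The functor $i_{!}$ preserves $r$-connectedness.

The category is equivalent to that of modules over $\Sigma^{\infty}_{+}\Omega L$. An object $E$ is \emph{compact} if $[E,-]$ commutes with filtered colimits. Compact objects are closed under shifts, cofibers and retracts, and include $i_{!}Z$ for every finite spectrum $Z$. If $E$ is compact and $r$-connected, then $\pi_{r+1}E$ is finitely generated over $\Z[\pi_{1}L]$; see \cite[\S7.2.4]{lurie}.

A space $X$ with a map to $L$ determines an object $\bS[X]$ with fiber $\Sigma^{\infty}_{+}X_{0}$, where $X_{0}$ is the homotopy fiber of $X\to L$. This construction preserves homotopy colimits. Given $Y\to X\to L$, write $\bS[X,Y]$ for the cofiber of $\bS[Y]\to\bS[X]$. It is compact if $X$ and $Y$ have the homotopy types of finite complexes. If $X\to L$ is null-homotopic, it is the induced object $i_{!}\Sigma^{\infty}(X/Y)$. Quotients always denote homotopy cofibers.

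\subsubsection{The universal reduced class}\label{sec:universal}
Define $\beta\in H^{0}(L;C)=[\bS_{L},C]$ by the cofiber sequence:
\begin{equation*}
  i_{!}\bS\longrightarrow\bS_{L}\overset{\beta}{\longrightarrow}C,
\end{equation*}
in which the first map is the counit. By adjunction, a class $\bS_{L}\to E$ is reduced if and only if it factors through $\beta$. Writing $\beta^{m}:\bS_{L}\to C^{\otimes m}$ for the cup power, we obtain:
\begin{equation}\label{eq:beta}
  \cl(L)<m\iff\beta^{m}=0.
\end{equation}
The fiber of $\beta^{m}$ is $\bS[G]$, where $G\to L$ is the $m$-fold fiberwise join of the path fibration. Thus $\beta^{m}=0$ says that this Ganea fibration has a stable section, which is the condition defining the $Q$-category in \cite{sst}. We will not need this identification.

The next lemma is a standard nilpotence argument; compare \cite{christensen,mathew}.

\begin{lemma}\label{lem:ghost}
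  Let $0=E_{0}\to\dots\to E_{t}=E$ be maps whose successive cofibers are retracts of induced objects. Then $\beta^{t}\otimes E:E\to C^{\otimes t}\otimes E$ is null.
\end{lemma}
\begin{proof}
  The case $t=1$ follows from \eqref{eq:projection} and $i^{*}\beta=0$. In general, that case shows that $\beta\otimes E$ lifts to a map $E\to C\otimes E_{t-1}$. By induction, multiplying this lift by $\beta^{t-1}$ gives zero.
\end{proof}

\subsubsection{The lower bound}\label{sec:lower}
For completeness we prove the inequality of \cite{mv} in this language. Suppose $\phi(L)\cap L$ is finite. By \cite{ls,sikorav}, its points correspond bijectively to the critical points of a function $S:L\times\R^{N}\to\R$ which equals a non-degenerate quadratic form on $\R^{N}$, of index $\lambda$ say, outside a compact set. Put $X^{a}=\{S<a\}$. Choose regular values $a_{0}<\dots<a_{t}$ such that every critical value lies in $(a_{0},a_{t})$ and each interval $(a_{j-1},a_{j})$ contains exactly one. Then:
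\begin{equation*}
  \bS[X^{a_{t}},X^{a_{0}}]\simeq\bS[L\times D^{\lambda},L\times S^{\lambda-1}]\simeq\Sigma^{\lambda}\bS_{L}.
\end{equation*}
Let $c$ be the critical value in $(a_{j-1},a_{j})$, and let $U\subset X^{a_{j}}$ be a union of disjoint small open balls around the critical points of value $c$. For small $\epsilon$, the negative gradient flow carries $X^{c+\epsilon}$ into $X^{c-\epsilon}\cup U$. Hence $\bS[X^{a_{j}},X^{a_{j-1}}]$ is a retract of:
\begin{equation*}
  \bS[X^{c-\epsilon}\cup U,X^{c-\epsilon}]\simeq\bS[U,U\cap X^{c-\epsilon}],
\end{equation*}
which is induced because $U\to L$ is null-homotopic. Lemma \ref{lem:ghost} gives $\beta^{t}=0$, and so $\cl(L)+1\le t\le\#(\phi(L)\cap L)$.

\subsection{Finite filtrations}\label{sec:filtrations}
From here until the end of \S\ref{sec:shear} we fix an integer $m\ge2$ with $\beta^{m}=0$.

An \emph{$(r,t)$-filtration} of $G$ is a sequence $0=G_{0}\to\dots\to G_{t}=G$ whose successive cofibers are of the form $i_{!}Z_{j}$, with $Z_{j}$ a finite $r$-connected spectrum, possibly zero. A finite direct sum of objects with $(r,t)$-filtrations has an $(r,t)$-filtration. If $G$ has an $(r,t)$-filtration and $G'$ has an $(r,t')$-filtration, then the cofiber of any map $G'\to G$ has an $(r,t+t')$-filtration: list the $G_{j}$, and then the cofibers of the maps $G'_{j}\to G$.

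\begin{lemma}\label{lem:complement}
  If $E$ is compact and $r$-connected, there is a compact $(r+1)$-connected $E'$ such that $E\oplus E'$ has an $(r,m)$-filtration.
\end{lemma}
\begin{proof}
  We construct maps $E=F_{0}\to F_{1}\to\dots\to F_{m}$, with composites $u_{j}:E\to F_{j}$, such that:
  \begin{enumerate}
  \item $F_{j}$ is compact and $(r+j)$-connected,
  \item $F_{j+1}$ is the cofiber of a map $i_{!}Z_{j+1}\to F_{j}$, with $Z_{j+1}$ finite and $r$-connected,
  \item $\beta^{m-j}\otimes u_{j}:E\to C^{\otimes(m-j)}\otimes F_{j}$ is null.
  \end{enumerate}
  For $j=0$, (iii) is the hypothesis $\beta^{m}=0$. Suppose $F_{j}$ is given and $j<m$. Represent $i^{*}F_{j}$ by a CW spectrum with cells of dimension greater than $r+j$. For each finite subspectrum $Z$, let $F_{Z}$ be the cofiber of $i_{!}Z\to F_{j}$. The filtered colimit of the maps $F_{j}\to F_{Z}$ is the cofiber of the counit $i_{!}i^{*}F_{j}\to F_{j}$. By \eqref{eq:projection} this is the map $\beta\otimes F_{j}:F_{j}\to C\otimes F_{j}$.

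  It follows from (iii) that the maps $E\to C^{\otimes(m-j-1)}\otimes F_{Z}$ become null in the colimit. As $E$ is compact, they are null for all sufficiently large $Z$. Since $\pi_{r+j+1}F_{j}$ is finitely generated over $\Z[\pi_{1}L]$, we may also take $Z$ so large that $i_{!}Z\to F_{j}$ is onto in degree $r+j+1$. Then $Z_{j+1}=Z$ and $F_{j+1}=F_{Z}$ have the required properties.

  Let $G_{j}$ be the fiber of $u_{j}$. By (ii), the $G_{j}$ form an $(r,m)$-filtration of $G_{m}$. By (iii), $u_{m}$ is null, so $G_{m}\simeq E\oplus\Sigma^{-1}F_{m}$. The second summand is compact and $(r+m-1)$-connected, and $m\ge2$.
\end{proof}

\begin{prop}\label{prop:swindle}
  Let $E$ be compact and $r$-connected. For every integer $b$ there is a map $G\to E$ with $b$-connected cofiber, where $G$ has an $(r,2m)$-filtration.
\end{prop}
\begin{proof}
  Iterating Lemma \ref{lem:complement} gives compact objects $E^{0}=E,E^{1},E^{2},\dots$ such that $E^{j}$ is $(r+j)$-connected and $E^{j}\oplus E^{j+1}$ has an $(r,m)$-filtration. Consider the map:
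  \begin{equation*}
    (E^{1}\oplus E^{2})\oplus\dots\oplus(E^{2t-1}\oplus E^{2t})\longrightarrow(E^{0}\oplus E^{1})\oplus\dots\oplus(E^{2t-2}\oplus E^{2t-1})
  \end{equation*}
  which is the identity on the common summands and zero on $E^{2t}$. Both sides have $(r,m)$-filtrations, so the cofiber $G\simeq E\oplus\Sigma E^{2t}$ has an $(r,2m)$-filtration. The projection $G\to E$ has cofiber $\Sigma^{2}E^{2t}$, which is $b$-connected for large $t$.
\end{proof}

\subsection{Realizing a filtration by cones}
In this section $Y\to X\to L$ are maps between spaces with the homotopy types of finite complexes. We assume that $Y\to X$ and $Y\to L$ are both $r$-connected, and that $2\le r\le b\le 2r$.

A \emph{cone extension} of $Y$ is a factorization $Y\to Y\cup CA\to X$, where $A$ is a finite based complex whose cells, apart from the base point, have dimensions in $[r,b-1]$, and where the reduced cone $CA$ is attached along a map $A\to Y$. The new cells have dimension at least $r+1$, so the maps from $Y\cup CA$ to $X$ and to $L$ are again $r$-connected. As $CA$ is contractible, there is a cofiber sequence:
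\begin{equation}\label{eq:cone}
  i_{!}\Sigma^{\infty}\Sigma A\longrightarrow\bS[X,Y]\longrightarrow\bS[X,Y\cup CA].
\end{equation}

\begin{lemma}\label{lem:realize}
  Let $Z$ be a finite spectrum with cells of dimensions in $[r+1,b]$. Every map $i_{!}Z\to\bS[X,Y]$ is, up to equivalence, the first map of \eqref{eq:cone} for some cone extension.
\end{lemma}
\begin{proof}
  By the Freudenthal theorem, $Z\simeq\Sigma^{\infty}\Sigma A$ with $A$ as above. Let $Y_{0}$ and $X_{0}$ be the homotopy fibers over the base point of $L$, and choose a base point in $Y_{0}$. The maps $Y\to X$ and $Y_{0}\to X_{0}$ have the same homotopy fiber $\Phi$. By adjunction, the given map corresponds to a based map from $A$ to the last space in:
  \begin{equation*}
    \Phi\longrightarrow\Omega(X_{0}/Y_{0})\longrightarrow\Omega\,\Omega^{\infty}\Sigma^{\infty}(X_{0}/Y_{0}).
  \end{equation*}
  The maps $Y_{0}\to X_{0}$ and $Y_{0}\to\mathrm{pt}$ are $r$-connected, so the first arrow is $(2r-1)$-connected by the Blakers--Massey theorem. The space $X_{0}/Y_{0}$ is $r$-connected, so the second arrow is $2r$-connected by the Freudenthal theorem. Since $\dim A\le2r-1$, our map lifts up to homotopy to $A\to\Phi$.

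  This lift is a map $A\to Y$ together with an extension $CA\to X$. For the resulting cone extension, the first map of \eqref{eq:cone} is adjoint to the stabilization of $\Sigma A\to\Sigma\Phi\to X_{0}/Y_{0}$, as required.
\end{proof}

\begin{prop}\label{prop:cones}
  There are $2m$ successive cone extensions $Y=Y^{0}\to\dots\to Y^{2m}$ such that $Y^{2m}\to X$ is $b$-connected.
\end{prop}
\begin{proof}
  Apply Proposition \ref{prop:swindle} to $E=\bS[X,Y]$, and let $Q_{j}$ be the cofiber of $G_{j}\to E$. Then $Q_{0}=E$, the object $Q_{2m}$ is $b$-connected, and there are cofiber sequences:
  \begin{equation*}
    i_{!}Z_{j+1}\longrightarrow Q_{j}\longrightarrow Q_{j+1}.
  \end{equation*}
  We construct $Y^{j}$ together with a map $v_{j}:\bS[X,Y^{j}]\to Q_{j}$ whose fiber is $b$-connected, starting from $v_{0}=\mathrm{id}$.

  Give $Z_{j+1}$ a finite CW structure with cells of dimension greater than $r$, and let $Z$ be its $b$-skeleton. The cofiber of $v_{j}$ is $(b+1)$-connected, so $i_{!}Z\to Q_{j}$ lifts to $\bS[X,Y^{j}]$. Lemma \ref{lem:realize} realizes the lift by a cone extension $Y^{j+1}$. Passing to cofibers gives $v_{j+1}$, and a cofiber sequence:
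  \begin{equation*}
    \mathrm{fib}(v_{j})\longrightarrow\mathrm{fib}(v_{j+1})\longrightarrow i_{!}(Z_{j+1}/Z).
  \end{equation*}
  The outer terms are $b$-connected, which completes the induction.

  We conclude that $\bS[X,Y^{2m}]$ is $b$-connected. The homotopy fibers of $Y^{2m}$ and $X$ over $L$ are simply connected, because $r\ge2$. By the relative Hurewicz theorem the map between them is $b$-connected, and hence so is $Y^{2m}\to X$.
\end{proof}

\subsection{Doubling the connectivity of a cobordism}
We now replace cones by critical points. A cobordism $W$ from $\bd_{-}W$ to $\bd_{+}W$ is allowed to have a side boundary which is a product. We write $\Crit(W)$ for the least number of critical points of an admissible function on it. The definitions, and the classical facts we need, are in Appendix \ref{app}.

\begin{prop}\label{prop:doubling}
  Let $W\subset L$ be an $n$-dimensional cobordism such that $W\to L$ and $(W,\bd_{-}W)$ are $r$-connected. Suppose $2\le r\le b\le2r$ and $2b+3\le n$. Then $W$ is a cobordism $W'$ followed by a cobordism $R$, where:
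  \begin{enumerate}
  \item $\Crit(W')\le2m$,
  \item $(R,\bd_{-}R)$ is $b$-connected,
  \item $R\to W$ is $(n-b-1)$-connected. In particular, if $(W,\bd_{+}W)$ is $c$-connected and $c\le n-b-2$, then $(R,\bd_{+}R)$ is $c$-connected.
  \end{enumerate}
\end{prop}
\begin{proof}
  Apply Proposition \ref{prop:cones} with $Y=\bd_{-}W$ and $X=W$. Starting from a collar of $\bd_{-}W$, realize the $2m$ cones one after another by Lemma \ref{lem:thicken}. The result is a sub-cobordism $W'\subset W$, homotopy equivalent to $Y^{2m}$ over $W$. It is obtained from the collar by attaching $2m$ balls, so (i) follows from Lemma \ref{lem:ball}.

  The cobordism $W'$ is also obtained from the collar by attaching handles of index at most $b$. Let $R$ be the closure of $W\setminus W'$. The dual handles have index at least $n-b$, so both $R\to W$ and $\bd_{-}R\to W'$ are $(n-b-1)$-connected. This gives (iii). The composite $\bd_{-}R\to W'\to W$ is $b$-connected, and $R\to W$ is $(b+1)$-connected. This gives (ii).
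\end{proof}

Applying the proposition from below and then from above yields:

\begin{cor}\label{cor:two-sided}
  In Proposition \ref{prop:doubling}, suppose $(W,\bd_{+}W)$ is also $r$-connected. Then there is a cobordism $R\subset W$ with $\Crit(W)\le 4m+\Crit(R)$, such that both pairs $(R,\bd_{\pm}R)$ are $b$-connected and $R\to W$ is $(n-b-1)$-connected.\qed
\end{cor}

\subsection{The handles of low index}\label{sec:shear}
Assume $n\ge11$, and set:
\begin{equation*}
  k=\left\lfloor\frac{n-3}{4}\right\rfloor\ge2,\qquad s=k+1.
\end{equation*}
Thus $4k+3\le n\le4k+6$. A \emph{$k$-handlebody} is a compact manifold built from handles of index at most $k$. We write $\Gamma(h)$ for the graph of $\d h$.

\begin{prop}\label{prop:shear}
  There are disjoint codimension zero $k$-handlebodies $H_{-},H_{+}\subset L$ whose inclusions are $k$-connected, and such that each $H=H_{\pm}$ carries:
  \begin{enumerate}
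  \item a smooth function $h$ which attains its maximum exactly along $\bd H$ and has no critical points there,
  \item a Hamiltonian isotopy, compactly supported in $T^{*}(\mathrm{int}\,H)$, whose time-one map takes $\Gamma(h)$ to a Lagrangian meeting the zero-section in at most $2m+2$ points.
  \end{enumerate}
\end{prop}

The proof occupies \S\ref{sec:product}--\S\ref{sec:back}.

\subsubsection{A product neighborhood}\label{sec:product}
Let $K$ be the $k$-skeleton of a triangulation of $L$. A smooth regular neighborhood of a copy of $K$ in $\R^{2k+1}$ is a $k$-handlebody $V_{0}\simeq K$. Since $n>2(2k+1)$, the map $V_{0}\to K\to L$ is homotopic to a smooth embedding, and we can find two such embeddings with disjoint tubular neighborhoods. We carry out the rest of the construction in each of these separately.

The normal bundle of $V_{0}$ has rank $n-2k-1\ge k+s$, and its base has the homotopy type of a $k$-complex. It therefore splits as $\nu\oplus\R^{s}$. The disk bundle $V$ of $\nu$, with its corners rounded, is a $k$-handlebody of dimension $n-s$. The manifold $\hat V=V\cup(\bd V\times[1,\infty))$ is diffeomorphic to the interior of $V$. We thus obtain a $k$-connected open embedding:
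\begin{equation*}
  \hat V\times\R^{s}\subset L.
\end{equation*}
Fix a smooth function $f_{0}:\hat V\to[0,\infty)$ which is less than $1$ on the interior of $V$ and equals the second coordinate on $\bd V\times[1,\infty)$. On $\hat V\times\R^{s}$ define:
\begin{equation*}
  h(x,y)=f_{0}(x)+|y|^{2},\qquad \bar h(x,y)=f_{0}(x)-|y|^{2}.
\end{equation*}

\subsubsection{Simplifying the saddle}
Consider the compact region:
\begin{equation*}
  W=\{|\bar h|\le1\text{ and }h\le3\}.
\end{equation*}
In the coordinates $(f_{0},|y|^{2})$ it lies over the pentagon with vertices $(0,0)$, $(1,0)$, $(2,1)$, $(1,2)$ and $(0,1)$. It is a cobordism with:
\begin{equation*}
  \bd_{-}W=W\cap\{\bar h=-1\}\cong V\times S^{s-1},\qquad\bd_{+}W=W\cap\{\bar h=1\}\cong\bd V\times D^{s}.
\end{equation*}
Its side $W\cap\{h=3\}$ is $\bd V\times S^{s-1}\times[-1,1]$, with $\bar h$ as the last coordinate. Thus $\bar h$ is admissible on $W$, and all critical points of $\bar h$ lie in the interior of $W$.

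The region $W$ deformation retracts to $V\times\{0\}$: first push $x$ into $V$ along the collar, and then shrink $y$. Hence $W\to L$ is $k$-connected. The inclusion of $\bd_{-}W$ is homotopic to the projection $V\times S^{k}\to V$, so $(W,\bd_{-}W)$ is $k$-connected. The pair $(W,\bd_{+}W)\simeq(V,\bd V)$ is $(n-2k-2)$-connected, since the dual handles of $V$ have index at least $n-s-k=n-2k-1$.

Apply Proposition \ref{prop:doubling} with $r=k$, $b=2k$ and $c=n-2k-3$. For the remaining cobordism $R$, Lemma \ref{lem:trading} gives $\Crit(R)\le n-b-c-1=2$. Therefore $\Crit(W)\le2m+2$. Choose a minimizing function which agrees with $\bar h$ near $\bd W$, and extend it by $\bar h$. We obtain a smooth function:
\begin{equation*}
  g:\hat V\times\R^{s}\to\R
\end{equation*}
with at most $2m+2$ critical points, such that $g-\bar h$ has compact support.

\subsubsection{Shearing back}\label{sec:back}
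The graphs $\Gamma(\bar h+t(g-\bar h))$, $t\in[0,1]$, are the images of $\Gamma(\bar h)$ under the Hamiltonian isotopy given by fiberwise translation by $t\,\d(g-\bar h)$. Cutting off its Hamiltonian at large momenta does not affect these graphs. This gives a compactly supported Hamiltonian isotopy $\psi_{t}$ of $T^{*}(\hat V\times\R^{s})$ with $\psi_{1}(\Gamma(\bar h))=\Gamma(g)$.

Write points of $T^{*}\hat V\times T^{*}\R^{s}$ as $(x,\xi,y,\eta)$, and define the symplectomorphism:
\begin{equation*}
  \Psi(x,\xi,y,\eta)=(x,\xi,y+\eta,\eta).
\end{equation*}
It fixes the zero-section pointwise. It sends $(x,\d f_{0},y,-2y)$ to $(x,\d f_{0},-y,-2y)$, and hence $\Psi(\Gamma(\bar h))=\Gamma(h)$. The Hamiltonian isotopy $\Psi\psi_{t}\Psi^{-1}$ is compactly supported, and its time-one map takes $\Gamma(h)$ to $\Psi(\Gamma(g))$. This last Lagrangian meets the zero-section exactly at the critical points of $g$.

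Finally, $h$ is proper and has no critical values in $[1,\infty)$. For large $\rho$, the support of $\Psi\psi_{t}\Psi^{-1}$ lies over the interior of $H=\{h\le\rho\}$. This sublevel set is $V\times D^{s}$ with rounded corners, so it is a $k$-handlebody, and $H\to L$ is $k$-connected. This proves Proposition \ref{prop:shear}.\qed

\subsection{Proofs of the main results}
We use the inequality $\Crit(L)\le n+1$, which holds for all closed connected $n$-manifolds \cite{takens}.

\subsubsection{Proof of Theorem \ref{thm:main}}
The lower bound was proved in \S\ref{sec:lower}. Put $m=\cl(L)+1$, so that $m\ge 2$ and $\beta^{m}=0$ by \eqref{eq:beta}. We must show $\Arn(L)\le8m+9$. If $n\le10$, this follows from $\Arn(L)\le\Crit(L)\le11$.

Suppose $n\ge11$. Let $(H_{\pm},h_{\pm})$ be given by Proposition \ref{prop:shear}, and regard:
\begin{equation*}
  W=L\setminus\mathrm{int}(H_{-}\cup H_{+})
\end{equation*}
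as a cobordism from $\bd H_{-}$ to $\bd H_{+}$. The maps $W\to L$ and $\bd H_{\pm}\to H_{\pm}$ are $(n-k-1)$-connected, and the maps $H_{\pm}\to L$ are $k$-connected. Hence both pairs $(W,\bd_{\pm}W)$ are $k$-connected. Corollary \ref{cor:two-sided} with $r=k$ and $b=2k$, followed by Lemma \ref{lem:trading}, gives:
\begin{equation*}
  \Crit(W)\le4m+(n-4k-1)\le4m+5.
\end{equation*}
There is therefore a smooth function $f$ on $L$ which equals $h_{-}$ on $H_{-}$, equals a constant minus $h_{+}$ on $H_{+}$, and has at most $4m+5$ critical points in $W$.

Move the zero-section to $\Gamma(f)$ by a compactly supported Hamiltonian isotopy. Over $H_{-}$, follow this by the isotopy of Proposition \ref{prop:shear}. Over $H_{+}$, use the conjugate of the corresponding isotopy by $(q,p)\mapsto(q,-p)$. This conjugate is again Hamiltonian, and it does for $\Gamma(-h_{+})$ what the original does for $\Gamma(h_{+})$. The resulting Hamiltonian image of $L$ meets $L$ in at most:
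\begin{equation*}
  (2m+2)+(4m+5)+(2m+2)=8m+9
\end{equation*}
points.\qed

\subsubsection{Proof of Corollary \ref{cor:compare}}
For (i), by Theorem \ref{thm:main} it suffices to show $\cl(L')\le\cl(L)$. Let $p:L\to L'$ have a right homotopy inverse. Then $p^{*}\beta_{L'}$ is reduced, and a power of it vanishes only if the same power of $\beta_{L'}$ does. Now let $p:L'\to L$ be a covering, with fiber $F$ over the base point. Then $p^{*}\beta_{L}$ is the cofiber of $\bS[F]\to\bS_{L'}$. As $L'$ is connected, $\beta_{L'}$ vanishes on the discrete set $F$, so it factors through $p^{*}\beta_{L}$. In both cases the inequality follows from \eqref{eq:beta}.

For (ii), let $m=\Arn(L)$ and $m'=\Arn(L')$. By \S\ref{sec:lower} and Lemma \ref{lem:complement}, the compact objects $\bS_{L}$ and $\bS_{L'}$ are retracts of objects filtered with $m$ and $m'$ induced cofibers, respectively. The external product of these objects has a total filtration with $m+m'-1$ induced cofibers, and it has $\bS_{L\times L'}$ as a retract. By Lemma \ref{lem:ghost}, $\cl(L\times L')\le m+m'-2$. Now apply Theorem \ref{thm:main}.\qed

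\subsubsection{Proof of Theorem \ref{thm:log}}
Let $m=\Arn(L)$. Then $2\le m\le n+1$, and $\beta^{m}=0$ by \S\ref{sec:lower}. Put $d=\lfloor(n-3)/2\rfloor$. If $d<2m$, then $n\le4m+2$, so $x=(n+1)/m$ lies in $[1,6]$. On this interval $x\le4(1+\log_{2}x)$, and the first assertion follows from $\Crit(L)\le n+1$.

Suppose $d\ge2m$. Take a handle decomposition of $L$, ordered by index, with one $0$-handle and one $n$-handle. By Lemmas \ref{lem:ball} and \ref{lem:fuse}, the handles of index at most $2m$ can be replaced by $2m+1$ critical points. The same holds for the handles of index at least $n-2m$. Let $W$ be the cobordism between these two parts. Both pairs $(W,\bd_{\pm}W)$ are $2m$-connected, and $W\to L$ is $d$-connected.

Apply Corollary \ref{cor:two-sided} repeatedly, starting from $r=2m$ and taking $b=\min(2r,d)$ each time. The inclusion of the remaining cobordism into $L$ stays $d$-connected. We reach $b=d$ after at most $1+\log_{2}(d/2m)\le\log_{2}(n/2m)$ steps. By Lemma \ref{lem:trading}, what is left requires at most $n-2d-1\le3$ critical points. Altogether:
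\begin{equation*}
  \Crit(L)\le2(2m+1)+4m\log_{2}\frac{n}{2m}+3=4m\log_{2}\frac{n}{m}+5,
\end{equation*}
which implies the first assertion. The second follows because $m\ge2$.\qed

\appendix
\section{Cobordisms and degenerate critical points}\label{app}

The material in this appendix is classical. For the relation between balls and critical points see \cite{takens,cornea,st}.

\subsection{Admissible functions}
A \emph{cobordism} is a compact connected $n$-manifold with corners $W$ whose boundary is the union of two disjoint non-empty faces $\bd_{\pm}W$ and a \emph{side}. The side, which may be empty, is identified with the product of $\bd(\bd_{-}W)$ and an interval. Collars and cuts are always taken compatibly with this product structure, and all attachments take place away from the side.

A smooth function $W\to[a_{-},a_{+}]$ is \emph{admissible} if the preimage of $a_{\pm}$ is $\bd_{\pm}W$, there are no critical points on $\bd W$, and the restriction to the side is a function of the interval coordinate with positive derivative. Let $\Crit(W)$ be the least number of critical points of an admissible function.

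After reparametrizing the target, any two admissible functions agree on $\bd W$. By the uniqueness of collars, one of them can then be made to agree with the other near $\bd W$ without changing its number of critical points. In particular, $\Crit$ is subadditive under composition of cobordisms.

\subsection{Attaching a ball}
Let $\Sigma$ be a compact connected $(n-1)$-manifold, and let $N\subset\bd D^{n}$ be a compact codimension zero submanifold with non-empty boundary. To \emph{attach a ball} to $\Sigma\times[0,1]$ means to glue $D^{n}$ along an embedding of $N$ into the interior of $\Sigma\times\{1\}$, and to round the resulting corners. An ordinary handle is the case $N=S^{j-1}\times D^{n-j}$.

\begin{lemma}\label{lem:ball}
  A cobordism obtained by attaching a ball to $\Sigma\times[0,1]$ has an admissible function with one critical point.
\end{lemma}
\begin{proof}
  Choose a smooth $u:S^{n-1}\to\R$ with $N=\{u\le-1\}$ and with no critical values in $[-1,1]$. In polar coordinates, set $g(\rho\theta)=e^{1-1/\rho}u(\theta)$ and $g(0)=0$. This function is smooth on $\R^{n}$. Away from the origin, $\d g=0$ would force $u=0$ and $\d u=0$, so the origin is its only critical point.

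  The region $B=\{\rho\le1,\ |g|\le1\}$ is star-shaped, and the radial vector field is transverse to its faces. After rounding corners it is a ball, and radial projection identifies its face $\{g=-1\}$ with $N$. The face $\{\rho=1\}$ is $\bd N\times[-1,1]$, with $g$ as the second coordinate. Glue $(\Sigma\setminus\mathrm{int}\,N)\times[-1,1]$ to this face, and extend $g$ by the second coordinate. Just as for an ordinary handle, the result is diffeomorphic to the given cobordism.
\end{proof}

\begin{lemma}\label{lem:fuse}
  Attaching finitely many disjoint handles of one index $j$ to $\Sigma\times[0,1]$, where $1\le j\le n-2$, gives the same cobordism as attaching one ball.
\end{lemma}
\begin{proof}
  The attaching spheres have codimension at least two, so the complement of the attaching regions in $\Sigma\times\{1\}$ is connected. Join the handles in the pattern of a tree by disjoint arcs in this complement. Adding a thin half-tube along each arc does not change the diffeomorphism type of the cobordism. The handles and half-tubes together form a boundary connected sum of balls, which is a ball.
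\end{proof}

\subsection{Thickening a cone}

\begin{lemma}\label{lem:thicken}
  Suppose $b\ge2$ and $2b+3\le n$. Let $W'\subset W$ be obtained from a collar of $\bd_{-}W$ by attaching handles of index at most $b$. Let $(CA,A)\to(W,W')$ be a map, where $A$ is a finite complex with one vertex and $\dim A<b$. Then there is a sub-cobordism $W''\subset W$, obtained from $W'$ by attaching one ball, with $W'\cup CA\simeq W''$ over $W$. Moreover, $W''$ is obtained from $W'$ by attaching handles of index at most $b$.
\end{lemma}
\begin{proof}
  Let $R$ be the closure of $W\setminus W'$. The inclusions $\bd_{-}R\to W'$ and $R\to W$ are $(n-b-1)$-connected, so we may deform the map into $(R,\bd_{-}R)$.

  We first thicken $A$ inside $\bd_{-}R$, one cell at a time, starting with a disk around the vertex. Since $2(b-1)<n-1$, general position moves the next cell off the cores of the handles already constructed. The cell can then be pushed into the closure of their complement, with its boundary on their boundary. By the same inequality it can be made a smooth embedding, and a tubular neighborhood of it is a new handle. In this way the map on $A$ is deformed to a homotopy equivalence onto a codimension zero submanifold $N\subset\bd_{-}R$, built from handles of index less than $b$.

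  Next, start with $N\times[0,1]$ in a collar of $\bd_{-}R$, and thicken the cells of $CA\setminus A$ in the interior of $R$ in the same way. This is possible since $2b<n$. We obtain $B\subset R$ with $B\cap W'=N$, and a deformation of our map to a homotopy equivalence $(CA,A)\to(B,N)$.

  The manifold $B$ is contractible. Its handles have index at most $n-3$, so its boundary is simply connected. Since $n\ge6$, the h-cobordism theorem shows that $B$ is diffeomorphic to a ball \cite[\S9]{milnor}. Take $W''=W'\cup B$, with rounded corners. Adding $N\times[0,1]$ does not change the diffeomorphism type of $W'$, and the rest of $B$ consists of handles of index at most $b$.
\end{proof}

\subsection{Trading handles}
We use the handle trading theorem of Wall \cite{wall} in the following form. If $n\ge6$ and $(R,\bd_{-}R)$ is $a$-connected with $a\le n-4$, then all handles of index at most $a$ can be removed from a handle decomposition of $R$, and the only handles introduced have index $a+1$ or $a+2$.

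\begin{lemma}\label{lem:trading}
  Suppose $(R,\bd_{-}R)$ is $a$-connected and $(R,\bd_{+}R)$ is $c$-connected, where $a,c\ge2$ and $a+c\le n-3$. Then $\Crit(R)\le n-a-c-1$.
\end{lemma}
\begin{proof}
  Remove the handles of index at most $a$. Then turn the decomposition upside down and remove the dual handles of index at most $c$. The second step introduces only handles of index at least $n-c-2\ge a+1$. All indices now lie in $[a+1,n-c-1]$. Order the handles by index. The intermediate levels are connected, so by Lemmas \ref{lem:ball} and \ref{lem:fuse} each of the $n-a-c-1$ possible indices contributes at most one critical point.
\end{proof}

\end{document}
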